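\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\CC}{\mathcal C}
\newcommand{\head}[1]{\begin{center}{\bf\boldmath #1}\end{center}}
\begin{document}

\begin{center}{\large\bf On the Finite-Size Corrections to the Energy\\[1ex] of the Heisenberg Antiferromagnet}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Field theory predicts that the low-lying energies of the spin-1/2 Heisenberg antiferromagnet on a ring of $N$ sites have corrections of order $1/N$ which themselves depend logarithmically on $N$. For the ground state, and for the lowest state of any fixed total magnetization, we prove this in the form of a complete asymptotic expansion in the running coupling. In particular the central charge is 1 and its correction is asymptotic to $3/(8\log^3N)$. The proof extends to the Bethe equations the reduction to Hankel operators used by Tracy and Widom for the Gaudin integral equation.
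\end{abstract}

\head{1. Introduction}

Bethe \cite{Be} invented his Ansatz for the Heisenberg chain, which is still the standard example of a quantum magnet with no energy gap. (For background see \cite{Ga}.) With antiferromagnetic coupling the Hamiltonian is
\[H_N=\sum_{j=1}^N{\bf S}_j\cdot{\bf S}_{j+1},\]
where the ${\bf S}_j$ are spin-1/2 operators, ${\bf S}_{N+1}={\bf S}_1$, and $N$ is even. For an integer $S\ge0$ let $E_S$ be the lowest eigenvalue of $H_N$ on the subspace where $\sum S_j^z=S$. Thus $E_0$ is the ground state energy and $E_1-E_0$ is the singlet-triplet gap. Hulth\'en \cite{Hu} found that $E_0/N$ tends to $e_\infty=\frac14-\log2$.

The approach to this limit is one of the basic tests of conformal field theory. The next term in $E_0$ should be $-\pi^2/12N$ times the central charge, which should equal 1 \cite{Af,BCN}, and a marginally irrelevant interaction should add logarithmic corrections \cite{Ca}. Affleck, Gepner, Schulz and Ziman \cite{AGSZ} predicted that
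\begin{equation}\label{p1}
E_0=Ne_\infty-\frac{\pi^2}{12N}\Big(1+\frac{3}{8\log^3N}+\cdots\Big),
\end{equation}
\begin{equation}\label{p2}
E_1-E_0=\frac{\pi^2}{2N}\Big(1-\frac1{2\log N}+\cdots\Big).
\end{equation}
Woynarovich and Eckle \cite{WE} had already reached (\ref{p2}) from the Bethe equations, but in (\ref{p1}) they found $0.3433$ in place of $3/8$. Their calculation truncates the Euler-Maclaurin formula, and the error is not controlled. (See \cite{No} for numerical work.) Lukyanov \cite{Lu}, starting from an effective field theory, recovered $3/8$ and organized the corrections as a power series in a running coupling. Up to a choice of scale this is the small solution $g$ of
\begin{equation}\label{g}
\frac1g+\frac12\log g=\log N.
\end{equation}
The nonlinear integral equations of Kl\"umper, Batchelor and Pearce \cite{KBP} and of Destri and de Vega \cite{DV} give the central charge without truncation, but under assumptions on the location of the roots and on their scaling limit.

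Less has been proved. Yang and Yang \cite{YY} identified the ground state with a solution of the Bethe equations. Proofs that the roots have the expected limiting density are due to Kozlowski \cite{Ko} and to Duminil-Copin, Kozlowski, Krachun, Manolescu and Tikhonovskaia \cite{DKKMT}. Kozlowski also obtained the terms of order $1/N$ when the roots stay in a bounded interval, as they do at nonzero magnetization per site. For fixed $S$ the roots are unbounded. We know of no earlier proof of the logarithmic terms in (\ref{p1}) and (\ref{p2}), or even of the coefficient $\pi^2/12$.

Here we prove both predictions and extend them to all orders. {\it For each fixed $S\ge0$ there are real numbers $c_1(S),c_2(S),\ldots$ such that for every $k$, as $N\to\infty$ through even values,
\begin{equation}\label{main}
E_S=Ne_\infty+\frac{\pi^2}{N}\Big(-\frac1{12}+\frac{S^2}2+\sum_{j=1}^kc_j(S)\,g^j+O(g^{k+1})\Big).
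\end{equation}
The first coefficients are}
\begin{equation}\label{coef}
c_1(S)=-\frac{S^2}4,\qquad c_2(0)=0,\qquad c_3(0)=-\frac1{32}.
\end{equation}
With $\ell=\log N$, the expressions in parentheses in (\ref{p1}) and (\ref{p2}) are therefore
\[1+\frac3{8\ell^3}-\frac{9\log\ell}{16\ell^4}+O(\ell^{-4})\qquad{\rm and}\qquad
1-\frac1{2\ell}+\frac{\log\ell}{4\ell^2}+O(\ell^{-2}).\]
We do not evaluate the other coefficients, and we say nothing about states with complex roots, such as the excited singlets.

The method comes from Tracy and Widom's study \cite{TW} of the delta-function Fermi gas, and goes back to \cite{Wi}. They replace a convolution equation on a long interval by two half-line equations, solved by Wiener-Hopf factorization and joined by Hankel operators of small norm. The Neumann series is then an asymptotic expansion. The Bethe equations are discrete and nonlinear, but they have the same kernel, and their roots fill an interval of length about $(2/\pi)\log N$. The discreteness matters only near the ends of this interval. We treat it as an unknown source concentrated there, and apply the linear method to that source. The logarithmic corrections turn out to be the value of a Hankel form. That they come from the interaction of the two ends is known in the physics literature \cite{WE,Kl}. The number $3/8$ depends on the total mass of one end, which we determine by an exact sum rule.

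In Section 2 we carry out the Wiener-Hopf reduction for a general source. In Section 3 we show that it applies to the Bethe equations, and in Section 4 we expand the Hankel terms in powers of $g$. The coefficients (\ref{coef}) are computed in Sections 5 and 6, which already prove (\ref{p1}) and (\ref{p2}). The last section establishes the full expansion. Throughout, $C$, $c$ and the implied constants are independent of $N$ but may depend on $S$.

\head{2. Generalities}

Our Fourier transform is $\hat f(\xi)=\int e^{ix\xi}f(x)\,dx$, and we use the same letter for a kernel and its convolution operator. Define $K$ and $G$ by
\[K(x)=\frac1{\pi(1+x^2)},\qquad \hat G(\xi)=\frac1{1+e^{|\xi|}}.\]
Then $I+K$ is the Gaudin operator, with symbol $2\sigma$ where $\sigma(\xi)=(1+e^{-|\xi|})/2$. We have $I-G=(I+K)^{-1}$ and $K=G+G^2+\cdots$. The function $G$ is the convolution of $1/(2\pi(x^2+\frac14))$ with $1/(2\cosh\pi x)$, so it is positive, even, and decreasing on $\R^+$. Its integral is $1/2$ and $G(0)=\pi^{-1}\log2$.

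In the inversion integral for $G$, move each half of the real axis to a path that runs from $0$ to $-i$ and then horizontally. This gives, uniformly for $|\im x|\le3/4$,
\begin{equation}\label{G}
G(x)=\frac1{2\pi}\int_0^1e^{-tx}\tan(t/2)\,dt+O(e^{-\re x}),
\end{equation}
and the formula may be differentiated. In particular $G=O(|x|^{-2})$ and $G'=O(|x|^{-3})$ at both ends of the strip.

We begin with a single half-line. Let $\chi$ be the characteristic function of $\R^+$. If $f$ is defined on $\R$ and bounded on $\R^+$, then
\[Rf=\sum_{j\ge0}(G\chi)^jf\]
is the only solution of $v=f+G\chi v$ that is bounded on $\R^+$. The difference $Rf-f$ is bounded and analytic for $|\im x|<3/4$, and $|Rf|\le|f|+K\chi|f|$ on $\R$.

The Wiener-Hopf factorization of the symbol is $\sigma(\xi)=\sigma_+(\xi)\,\sigma_+(-\xi)$, where \cite[\S3]{TW}
\begin{equation}\label{kappa}
\kappa(t):=\sigma_+(it)=\sqrt\pi\,\Big(\frac t{2\pi e}\Big)^{t/2\pi}\,\Gamma\Big(\frac12+\frac t{2\pi}\Big)^{-1}.
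\end{equation}
So $\kappa(0)=1$ and $\kappa(\infty)=2^{-1/2}$. For $t\ge0$ let $e_t=R\,e^{-tx}$. On $\R^+$ this solves a Wiener-Hopf equation with symbol $1/2\sigma$, and the usual solution formula \cite{Kr} shows that $\chi e_t$ has Fourier transform $2\kappa(t)\sigma_+(\xi)/(t-i\xi)$. (For $t=0$ take a monotone limit.) Hence
\begin{equation}\label{ee}
\int_0^\infty e^{-t'x}e_t(x)\,dx=\frac{2\kappa(t)\kappa(t')}{t+t'},\qquad e_t(0)=\sqrt2\,\kappa(t).
\end{equation}
We use a device familiar from radiative transfer. Differentiating $e_t=e^{-tx}+G\chi e_t$ gives $e_t'+te_t=e_t(0)\,q$, where $q$ is the result of applying $R$ to the function $G$. Therefore
\begin{equation}\label{phi}
\phi_t(x):=\frac{e_t(x)}{\kappa(t)}=\sqrt2\,\Big(e^{-tx}+\int_0^xe^{-t(x-x')}q(x')\,dx'\Big).
\end{equation}
The singularity of $e_t$ at $t=0$ is thus entirely in the factor $\kappa(t)$.

Let $X$ be the real Banach space of functions analytic for $|\im x|<1/4$ and real on $\R$, with norm
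\[\|\psi\|=\sup e^{-2|\re x|}\,|\psi(x)|.\]
By (\ref{phi}), $\phi_t$ is a smooth $X$-valued function of $t\in[0,1]$. For $\nu$ in the dual space $X^*$, extended by complex linearity, put $G\nu(x)=\langle\nu,G(x-\cdot)\rangle$. This is analytic and $O(\|\nu\|(1+|x|)^{-2})$ for $|\im x|<1/2$. It follows that $RG\nu$ is bounded in this wider strip, so $RG:X^*\to X$ is compact. Also
\begin{equation}\label{RG}
|RG\nu(x)|\le C\|\nu\|\,(1+x^2)^{-1}\qquad(x\in\R).
\end{equation}

Now we take two half-lines, a large distance $r$ apart. Suppose given a real odd function $s$, depending on $r$ but uniformly bounded. Measuring position from $r/2$, set $h(x)=s(x+r/2)$ for $x>-r/2$ and $h(x)=0$ otherwise, and
\begin{equation}\label{defs}
v(x)=\pi S+(Gs)(x+r/2),\qquad \nu=h-\chi v.
\end{equation}
If $\nu$ were zero, $s$ would vanish on $(-r/2,r/2)$ and satisfy a convolution equation outside it, as in \cite{TW}. We assume only that the source $\nu$ is concentrated near $x=0$ in the following weak sense:
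\begin{equation}\label{A}
e^{2|x|}\nu\in L^1,\ \text{and as an element of $X^*$ the norm of $\nu$ is $O(1)$.}
\end{equation}

Since $s$ is odd,
\[v(x)=\pi S+G\chi v(x)+G\nu(x)-\int G(x+x'+r)\,h(x')\,dx'.\]
The last term is a Hankel operator applied to $h$. Put
\[\tilde h(t)=\int e^{-tx}h(x)\,dx,\qquad\Psi(t)=\frac{t\,\tilde h(t)}{\kappa(t)},\qquad
\omega(t)=\frac{\tan(t/2)}{\pi t}\,\kappa(t)^2\,e^{-rt}.\]
Because $h=\chi v+\nu$ with $v$ bounded, $\Psi$ is uniformly bounded on $(0,1)$. Insert (\ref{G}) in the Hankel term. For the same reason its remainder contributes $O(e^{-r-\re x})$. Applying $R$ we obtain
\begin{equation}\label{v}
v=\pi S\phi_0+RG\nu-\frac12\int_0^1\omega(t)\,\Psi(t)\,\phi_t\,dt+O(e^{-r}),
\end{equation}
where the error is bounded both in $X$ and uniformly on $\R^+$.

Next, $\tilde h(t)=\langle\nu,e^{-tx}\rangle+\int_0^\infty e^{-tx}v\,dx$. By the symmetry of $G$,
\[\int_0^\infty e^{-tx}\,RG\nu\,dx=\langle\nu,G\chi e_t\rangle=\langle\nu,e_t-e^{-tx}\rangle.\]
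So (\ref{v}) and (\ref{ee}) give, uniformly on $(0,1)$,
\begin{equation}\label{Psi}
\Psi+U\Psi=2\pi S+t\,\langle\nu,\phi_t\rangle+O(e^{-r}),\qquad
U\Psi(t):=\int_0^1\frac t{t+t'}\,\omega(t')\,\Psi(t')\,dt'.
\end{equation}
Up to conjugation by $t$ and an exponentially small term, $U$ is the Hankel operator of \cite{TW}, restricted to the imaginary axis. Its norm on $L^\infty(0,1)$ is at most $\int_0^1\omega=O(r^{-1})$.

The quantity we shall need is the Hankel form
\begin{equation}\label{Hdef}
\HH=\int_0^\infty\!\!\int_0^\infty s(\lambda)\,G'(\lambda+\mu)\,s(\mu)\,d\lambda\,d\mu.
\end{equation}
By the differentiated version of (\ref{G}), with the remainder estimated as before in each variable,
\begin{equation}\label{H}
\HH=-\frac12\int_0^1\omega(t)\,\Psi(t)^2\,dt+O(e^{-r}).
\end{equation}

\head{3. The Heisenberg chain}

Put $M=N/2-S$. To identify the right solution of the Bethe equations we pass through the anisotropic chain, in which the terms $S^z_jS^z_{j+1}$ are multiplied by $\cos\gamma$ with $0\le\gamma\le\pi/2$. For $m=1,2$ let
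\[\theta_m(\lambda)=2\arctan\big(\cot(m\gamma/2)\tanh\gamma\lambda\big).\]
This is analytic in $\gamma$ and equals $2\arctan(2\lambda/m)$ at $\gamma=0$. The Bethe equations for $\lambda_1<\cdots<\lambda_M$ are
\begin{equation}\label{bethe}
Z(\lambda_j)=\pi(2j-M-1),\qquad Z(\lambda):=N\theta_1(\lambda)-\sum_k\theta_2(\lambda-\lambda_k).
\end{equation}
When they hold, Bethe's vector is either zero or an eigenvector in our subspace, with eigenvalue \cite{Ga,YY}
\begin{equation}\label{eig}
\frac N4\cos\gamma-\sum_k\big(\cos\gamma+\cos\theta_1(\lambda_k)\big).
\end{equation}

Write $b=\lambda_M$. We call a solution {\it regular} if it is symmetric about zero and $Z'>0$ on $[-b,b]$. For a regular solution let
\[n(\lambda)=\frac12\sum_k{\rm sgn}(\lambda-\lambda_k),\qquad s=Z-2\pi n.\]
The function $s$ is odd and bounded. It jumps from $\pi$ to $-\pi$ at each root and increases between the roots, so $|s|\le\pi$ on $[-b,b]$.

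The Fourier transform of $\theta_m'/2\pi$ is $\sinh((\pi/\gamma-m)\xi/2)/\sinh(\pi\xi/2\gamma)$. The sum in (\ref{bethe}) is the convolution of $\theta_2'$ with $n=(Z-s)/2\pi$. Solving for $Z$ gives the equation of \cite{KBP,DV} in real form,
\begin{equation}\label{nlie}
Z=Z_0+G_\gamma s.
\end{equation}
Here
\[Z_0=\frac{\pi N}2-\eta,\qquad\eta(\lambda)=2N\arctan e^{-\pi\lambda},\qquad
\hat G_\gamma(\xi)=\frac{\sinh((\pi/\gamma-2)\xi/2)}{\sinh((\pi/\gamma-1)\xi/2)}\,\frac1{2\cosh(\xi/2)},\]
and $G_0=G$. Each factor of $\hat G_\gamma$ is the transform of a nonnegative even function that is nonincreasing on $\R^+$, so $G_\gamma$ is also such a function. Since $0\le\hat G_\gamma\le\hat G$, we have $\int G_\gamma\le1/2$ and $G_\gamma(0)\le\pi^{-1}\log2$. We note that
\[Z_0'=\pi N\,{\rm sech}\,\pi\lambda=\pi N\sin(\eta/N)\ge2\eta\qquad(\lambda\ge0),\]
and that (\ref{nlie}) reads
\begin{equation}\label{out}
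s=\pi S-\eta+G_\gamma s\qquad(\lambda>b).
\end{equation}

We derive bounds that hold for every regular solution. Let $\bar s$ equal $s$ on $(-b,b)$ and $\mp\pi$ for $\pm\lambda>b$. Then $s-\bar s$ is continuous, with derivative $Z'$ outside $[-b,b]$ and zero inside. Moreover $|G_\gamma'\bar s|\le2\pi G_\gamma(0)\le2\log2$. So if $-D=\min(0,\inf Z')$, then (\ref{nlie}) gives $Z'\ge Z_0'-2\log2-D/2$. Hence $D\le4\log2$ and
\begin{equation}\label{Zp}
Z'\ge Z_0'-4\log2\ge2\eta-4\log2\qquad(\lambda\ge0).
\end{equation}

On odd functions $G_\gamma$ acts on $\R^+$ with the nonnegative kernel $G_\gamma(\lambda-\mu)-G_\gamma(\lambda+\mu)$. So if $-\Sigma$ is the infimum of $s$ on $\R^+$, then $G_\gamma s\ge-\Sigma/2$ there. Consider $\lambda>b$. If $\eta(\lambda)\ge2\log2$, then $s(\lambda)>-\pi$ by (\ref{Zp}). Otherwise $s(\lambda)\ge-2\log2-\Sigma/2$ by (\ref{out}). As $4\log2<\pi$, this forces $\Sigma=\pi$, and therefore
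\begin{equation}\label{low}
s(\lambda)\ge-2\log2-\pi/2>-\pi\qquad\text{if $\lambda>b$ and $\eta(\lambda)\le2\log2$}.
\end{equation}
Similarly (\ref{out}) gives $s\le\pi\max(1,2S)$ on $\R^+$. Letting $\lambda\downarrow b$ in (\ref{out}), and then using (\ref{Zp}), we find
\begin{equation}\label{apriori}
\pi/2\le\eta(b)\le C,\qquad Z'\ge Z_0'/10\ \text{ on }[-b,b].
\end{equation}

The following continuation argument is in the manner of \cite{YY,DKKMT}. At $\gamma=\pi/2$ we have $\theta_2=0$ and $Z=Z_0$. There is then a regular solution, and it gives the free-fermion ground state of the subspace. At any regular solution the Jacobian matrix of (\ref{bethe}),
\[Z'(\lambda_j)\,\delta_{jk}+\theta_2'(\lambda_j-\lambda_k),\]
is positive definite, because $\theta_2'$ has nonnegative Fourier transform. So the solution continues analytically in $\gamma$, and stays symmetric by uniqueness. Regularity is an open condition, and by (\ref{apriori}) it is preserved in the limit. Indeed the roots stay bounded, and they cannot collide since the values of $Z$ at them differ by multiples of $2\pi$. Thus the solution continues to $\gamma=0$.

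After every second spin is rotated by $\pi$ about the $z$-axis, the Perron-Frobenius theorem shows that the lowest eigenvalue in the subspace is simple for all $\gamma$. It is therefore analytic in $\gamma$. It equals (\ref{eig}) near $\gamma=\pi/2$, where Bethe's vector is nonzero, and so it equals (\ref{eig}) throughout. From now on $\gamma=0$, $s$ belongs to this solution, and
\begin{equation}\label{ES}
E_S=\frac N4-\frac12\sum_k\frac1{\lambda_k^2+1/4}.
\end{equation}

We take
\[r=\frac2\pi\log2N,\]
so that $b=r/2+O(1)$ by (\ref{apriori}). Since $s$ is uniformly bounded, so are all derivatives of $Gs$. Hence on $[0,b]$ the derivative $Z'$ is of exact order $Ne^{-\pi\lambda}$, and $Z''=O(Z')$. The functions
\[s_2=s^2/2-\pi^2/6,\qquad s_3=(s^3-\pi^2s)/6\]
are continuous, with $s_2'=sZ'$ and $s_3'=s_2Z'$. An integration by parts therefore gives, for $f\in C^1[0,b]$,
\begin{equation}\label{osc}
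\Big|\int_0^bsf\,d\lambda\Big|+\Big|\int_0^bs_2f\,d\lambda\Big|
\le C\sup_{[0,b]}\frac{|f|}{Z'}+C\int_0^b\frac{|f|+|f'|}{Z'}\,d\lambda.
\end{equation}

This verifies (\ref{A}). With $x=\lambda-r/2$, a function $\psi\in X$ satisfies $|\psi|+|\psi'|\le C\|\psi\|e^{2|x|}$, while $Z'\ge ce^{-\pi x}$ on $[0,b]$. So the integral of $h\psi$ over that range is $O(\|\psi\|)$. For $\lambda>\max(b,r/2)$ we have $\nu=-\eta=O(e^{-\pi x})$ by (\ref{out}). What remains of $\nu$ is a bounded function on a bounded interval. All the formulas of Section 2 thus apply, and their error $e^{-r}$ equals $(2N)^{-2/\pi}$.

\head{4. Expansion of the Hankel terms in powers of $g$}

The factor $\kappa(t)^2$ contains $t^{t/\pi}$, so an expansion in $1/r$ would involve powers of $\log r$. The coupling (\ref{g}) removes them. (The same device is used for linear equations in \cite{BBHV}.) Substituting $t=g\tau$ and using (\ref{kappa}) we find
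\begin{equation}\label{om}
\omega(t)\,dt=g\,A(g\tau)\,e^{-2\tau/\pi}\,\tau^{g\tau/\pi}\,d\tau,\qquad
A(t)=\frac{\tan(t/2)\,(8\pi e)^{-t/\pi}}{t\,\Gamma(\frac12+\frac t{2\pi})^2}.
\end{equation}
The function $A$ is smooth on $[0,1]$ and $A(0)=1/2\pi$. For small $g$ and $\tau\le1/g$ we have $\tau^{g\tau/\pi}\le e^{\tau/\pi}$. In particular, for fixed $j\ge0$,
\begin{equation}\label{mom}
\int_0^1t^j\,\omega(t)\,dt=\frac{\Gamma(j+1)}{2\pi}\Big(\frac{\pi g}2\Big)^{j+1}(1+O(g)).
\end{equation}

For any $\nu\in X^*$ let $\Psi_\nu=(I+U)^{-1}(2\pi S+t\langle\nu,\phi_t\rangle)$. Let $F(\nu)$ and $B(\nu)$ be the right sides of (\ref{v}) and (\ref{H}) with $\Psi_\nu$ in place of $\Psi$ and with the error terms dropped. By (\ref{Psi}), the quantities of Section 3 satisfy
\begin{equation}\label{FB}
v=F(\nu)+O(e^{-r}),\qquad\HH=B(\nu)+O(e^{-r}).
\end{equation}

Expand $(I+U)^{-1}$ in its Neumann series. Stopping before $U^k$ makes an error $O(g^k)$. Each term that results is an integral
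\[\int_{[0,1]^p}\Pi(t_1,\ldots,t_p)\,f(t_1,\ldots,t_p)\,\omega(t_1)\cdots\omega(t_p)\,dt_1\cdots dt_p.\]
Here $\Pi$ is a product of factors $t_i/(t_i+t_j)$, so it is bounded and is unchanged by the scaling $t_i=g\tau_i$. The function $f$ is smooth and independent of $r$. It is $X$-valued and affine in $\nu$ in the case of $F$, and scalar and quadratic in $\nu$ in the case of $B$.

Use (\ref{om}), remove the factor $g^p$, and apply Taylor's theorem in $g$ to the integrand. Every derivative is bounded by a polynomial in the $\tau_i$ times $e^{-\sum\tau_i/\pi}$. So the remainders are integrable, and the range of integration may be extended to $(\R^+)^p$ with error $O(e^{-c/g})$. We conclude that there are asymptotic expansions, uniform for bounded $\nu$,
\begin{equation}\label{exp}
F(\nu)\sim\sum_{j\ge0}g^jF_j(\nu),\qquad B(\nu)\sim\sum_{j\ge1}g^jB_j(\nu).
\end{equation}
The $F_j:X^*\to X$ are continuous affine maps, the $B_j$ are continuous quadratic polynomials, and $F_0(\nu)=\pi S\phi_0+RG\nu$.

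\head{5. Calculation of $E_S$}

By (\ref{nlie}) we have
\begin{equation}\label{y}
2\pi n=Z_0-y,\qquad y:=(I-G)s.
\end{equation}
Write the sum in (\ref{ES}) as an integral against $dn$. The term $Z_0$ produces $Ne_\infty$. In the other term we use that $I-G$ takes $1/(2\pi(\lambda^2+\frac14))$ to $1/(2\cosh\pi\lambda)$. With $T=\tanh\pi\lambda$ the result is the exact formula
\[E_S-Ne_\infty=-\frac14\int s\,({\rm sech}\,\pi\lambda)'\,d\lambda=\frac1{2N}\int_0^\infty s\,Z_0'\,T\,d\lambda.\]

We substitute $Z_0'=Z'-G's$. Since $s(\infty)=2\pi S$ and $T'=O(e^{-2\pi\lambda})$, the estimate (\ref{osc}) gives
\[\int_0^\infty sZ'\,T\,d\lambda=s_2(\infty)-\int_0^\infty s_2\,T'\,d\lambda=2\pi^2S^2-\frac{\pi^2}6+O(N^{-1}).\]
(The integral over $\lambda>b$ is $O(N^{-2})$.) In the same way $T$ may be replaced by 1 in $\int_0^\infty s\,(G's)\,T\,d\lambda$, with error $O(N^{-1})$.

What is left is the limit as $L\to\infty$ of
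\[\int_0^Ls(\lambda)\int_{-\infty}^\infty G'(\lambda-\mu)\,s(\mu)\,d\mu\,d\lambda.\]
The part with $\mu<0$ tends to $-\HH$. As in \cite{KBP,DV}, the part with $0<\mu<L$ vanishes because $G'$ is odd. By dominated convergence the part with $\mu>L$ tends to $s(\infty)^2\int_0^\infty G=\pi^2S^2$. Hence
\begin{equation}\label{EH}
E_S=Ne_\infty+\frac1{2N}\Big(\pi^2S^2-\frac{\pi^2}6+\HH\Big)+O(N^{-2}).
\end{equation}

Equation (\ref{Psi}) gives $\Psi(t)=2\pi S+O(t+g)$. So by (\ref{H}) and (\ref{mom}),
\begin{equation}\label{H1}
\HH=-\frac{\pi^2S^2}2\,g+O(g^2).
\end{equation}
This is (\ref{main}) for $k=1$, with $c_1(S)=-S^2/4$. In particular it proves (\ref{p2}).

\head{6. Calculation of $E_0$}

Now $S=0$, and the leading term of $\HH$ depends on the mass $\tilde h(0)=\int_0^\infty s\,d\lambda$ of one end. We show that this tends to $-1$.

We first bound the tail of $s$. The odd function $k(\lambda)=K(\lambda-r/2)-K(\lambda+r/2)$ is positive on $\R^+$, and for $x=\lambda-r/2\ge0$ it is of exact order $r/((1+x^2)(x+r))$. For such $x$, and $|\im x'|<1/4$,
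\[e^{-2|\re x'|}\,|G(x-x')-G(x+x'+r)|\le Ck(\lambda).\]
This follows from $G=O(|x|^{-2})$ when $x\le r$, and from $G'=O(|x|^{-3})$ when $x>r$ and $|\re x'|\le x/2$. In the remaining case the exponential suffices.

Let $V$ be the odd function that equals $|Gs|$ for $\lambda>r/2$ and zero on $(0,r/2)$. Since $h=\chi v+\nu$, the last inequality and (\ref{A}) give $V\le Ck+GV$ on $\R^+$. The operator $G$ preserves positivity on $\R^+$ for odd functions, so iteration gives $V\le C(k+Kk)$. As the convolution of $K$ with itself is $2/(\pi(4+x^2))$, we have $Kk\le2k$. Thus
\begin{equation}\label{tail}
|v(x)|\le\frac{Cr}{(1+x^2)(x+r)}\qquad(x>0).
\end{equation}
Together with (\ref{A}) this implies
\begin{equation}\label{tail2}
\tilde h(t)=\tilde h(0)+O(\sqrt t),\qquad\int_{-\infty}^\infty\lambda\,s(\lambda)\,d\lambda=r\,\tilde h(0)+O(\log r).
\end{equation}

To evaluate the last integral in another way, let $Q(\lambda)=\prod(\lambda-\lambda_k)$ and
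\[W(\lambda)=\frac{\lambda^N}{Q(\lambda+i/2)\,Q(\lambda-i/2)}.\]
Exponentiating (\ref{bethe}) gives
\[\Big(\frac{\lambda_k+i/2}{\lambda_k-i/2}\Big)^N=-\frac{Q(\lambda_k+i)}{Q(\lambda_k-i)}.\]
This says that the residues of $W$ at $\lambda_k+i/2$ and $\lambda_k-i/2$ are opposite, a fact that Pronko and Stroganov \cite{PS} used to construct the second solution of Baxter's equation. Since $N=2M$ we have $W(\infty)=1$, so for some constants $d_k$
\[1-W(\lambda)=\sum_k\frac{d_k}{(\lambda-\lambda_k)^2+1/4}.\]
Integrating this, and comparing with the expansion of $W$ at infinity, we get
\[\int_{-\infty}^\infty(1-W)\,d\lambda=2\pi\sum_kd_k=2\pi\Big(\frac M4-\sum_k\lambda_k^2\Big).\]

The function $y$ of (\ref{y}) is odd, uniformly bounded, and equal to $-\eta$ for $\lambda>b$. So $2\pi\sum\lambda_k^2=\pi N/4+2\int\lambda y\,d\lambda$. Also $\int\lambda y\,d\lambda=\frac12\int\lambda s\,d\lambda$, because $\int_0^\infty\lambda\,(G(\lambda-\mu)-G(\lambda+\mu))\,d\lambda=\mu/2$. The terms of order $N$ cancel, leaving the sum rule
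\begin{equation}\label{sum}
\int_{-\infty}^\infty\lambda\,s(\lambda)\,d\lambda=-\int_{-\infty}^\infty(1-W(\lambda))\,d\lambda.
\end{equation}

It remains to see that $W$ is close to 0 for $|\lambda|<r/2$ and close to 1 outside. We use
\[\int_{-\infty}^\infty\frac{\log((\lambda-\mu)^2+1/4)}{2\cosh\pi\mu}\,d\mu=\log\Big(\lambda\coth\frac{\pi\lambda}2\Big).\]
This holds by residues, since the right side is analytic in the strip $|\im\lambda|<1$ and its values at $\lambda\pm i/2$ add up to $\log(\lambda^2+1/4)$. With (\ref{y}) it gives
\[W=\tanh^N(\pi\lambda/2)\,e^{\Theta},\qquad
\Theta(\lambda)=\frac1\pi\int\frac{\lambda-\mu}{(\lambda-\mu)^2+1/4}\,y(\mu)\,d\mu.\]
The properties of $y$ just listed show that $\Theta=O(r^2/\lambda^2)$ for $\lambda\ge r^2$.

For smaller $\lambda$ we take Fourier transforms and find that $\Theta=\Phi s$, where
\[\Phi(x)=\frac1{2\pi}\int_0^\infty\frac{\sin x\xi}{\cosh(\xi/2)}\,d\xi.\]
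This kernel is analytic and $O((1+|x|)^{-1})$ for $|\im x|\le1/4$. So (\ref{A}) and (\ref{tail}) give $\Theta=O((1+|x|)^{-1})$ for $\lambda=x+r/2\ge0$.

Consequently $W\le C\exp(-e^{-\pi x})$ for $-r/2\le x\le0$, and $|1-W|\le C(|\Theta|+e^{-\pi x})$ for $x>0$. As $W$ is even, these bounds give
\[\int_{-\infty}^\infty(1-W)\,d\lambda=r+O(\log r).\]
Comparing with (\ref{sum}) and (\ref{tail2}) we obtain $\tilde h(0)=-1+O(r^{-1}\log r)$.

Thus $\Psi(t)=-t\,(1+O(\sqrt t+r^{-1}\log r))$, and (\ref{H}) and (\ref{mom}) give
\begin{equation}\label{H3}
\HH=-\frac{\pi^2}{16}\,g^3\,(1+o(1)).
\end{equation}
Substituting this in (\ref{EH}) proves (\ref{p1}).

\head{7. The expansion to all orders}

So far we have used only that $\nu$ is bounded. For (\ref{main}) we need an expansion of $\nu$ itself, and this will come from the nonlinear relation that determines $\nu$ from $v$. We now show the dependence on $N$ by a subscript and use the variable $x=\lambda-r/2$. Then
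\[\eta_N=2N\arctan(e^{-\pi x}/2N),\qquad z_N:=Z-\pi M=v_N-\eta_N.\]
The roots, counted from the right, are the points where $z_N=-\pi,-3\pi,\ldots$.

The $v_N$ are uniformly bounded for $|\im x|<3/4$, so they form a relatively compact set in $X$. Let $v_*$ be a limit point, and for the moment let $N$ run through a sequence along which $v_N\to v_*$. Put $z_*=v_*-e^{-\pi x}$. The bounds (\ref{Zp}), (\ref{low}) and (\ref{apriori}) pass to the limit. They show that there are points $x_1>x_2>\cdots$ with $z_*(x_k)=-(2k-1)\pi$, and that
\[z_*'\ge\pi e^{-\pi x}/10\quad(x\le x_1),\qquad z_*>-\pi\quad(x>x_1).\]
Since $v_*$ is bounded, $e^{-\pi x_k}$ and $z_*'(x_k)$ are of exact order $k$. Let $j_*(x)$ be the number of $k$ with $x_k>x$, which is also the number with $z_*(x)<-(2k-1)\pi$. Dominated convergence in (\ref{defs}) gives
\begin{equation}\label{lim}
v_*=\pi S+G(z_*+2\pi j_*).
\end{equation}

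Fix $a>x_1$ so close to $x_1$ that $z_*'>0$ on $[x_1,a]$ and $z_*(a)<0$. Let $z$ be any of $z_*$, $v_N-e^{-\pi x}$, or $z_N$, where $N$ is large and in the last case $\re x\ge-r/2$. Then $z'\ge ce^{-\pi x}$ for real $x\le a$, and $z''=O(e^{-\pi\re x})$ for $\re x\le a$ and $|\im x|<1/4$. So for some small $\delta>0$,
\begin{equation}\label{Im}
\im z\ge c\,e^{-\pi\re x}\,\im x\qquad(\re x\le a,\ \ 0\le\im x\le\delta).
\end{equation}
Let $\CC$ be the path that runs horizontally from $-\infty+i\delta$ to $a+i\delta$ and then down to $a$. For $v\in X$ near $v_*$, and with $z=v-e^{-\pi x}$, define $\NN(v)\in X^*$ by
\[\langle\NN(v),\psi\rangle=2\im\int_\CC\log(1+e^{iz})\,\psi\,dx+\int_a^0v\,\psi\,dx-\int_a^\infty e^{-\pi x}\,\psi\,dx.\]
The logarithm has its principal value.

\vspace{1ex}\noindent{\bf Lemma 1}. The map $\NN$ is smooth near $v_*$, and $\nu_N=\NN(v_N)+O(N^{-1/3})$ in $X^*$.

\vspace{1ex}\noindent{\bf Proof}. On the horizontal part of $\CC$, (\ref{Im}) and the inequality $\pi>2$ show that $|e^{iz}|\le\exp(-ce^{-\pi\re x})$ for all $v$ near $v_*$. On the vertical part $1+e^{iz_*}$ lies in a compact subset of the open right half-plane. So the logarithm has a power series in $v-v_*$ that converges in $L^1(\CC)$ with weight $e^{2|\re x|}$. This gives the smoothness.

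For large $N$ we have $h_N=2\im\log(1+e^{iz_N})$ on $(-r/2,a)$, and $h_N=z_N$ for $x>a$. By (\ref{Im}) the integral of $\psi\log(1+e^{iz_N})$ over $(-r/2,a)$ may be moved to the other three sides of the rectangle of height $\delta$. On the left side $|e^{iz_N}|\le e^{-cN\im x}$ and $|\psi|\le e^r\|\psi\|$, so that side contributes $O(N^{2/\pi-1})\|\psi\|$. On the other two sides, and on $(a,\infty)$, we replace $\eta_N$ by $e^{-\pi x}$. The difference is $O(N^{-2}e^{-3\pi\re x})$, so by (\ref{Im}) this costs $O(N^{-2})\|\psi\|$. The part of $\CC$ with $\re x<-r/2$ is exponentially small in $N$. Since $1-2/\pi>1/3$, the lemma follows.\hfill$\Box$

\vspace{1ex}
By Lemma 1, (\ref{FB}) and (\ref{exp}),
\begin{equation}\label{fix}
v_*=\pi S\phi_0+RG\,\NN(v_*).
\end{equation}

\noindent{\bf Lemma 2}. The whole sequence $v_N$ converges to $v_*$.

\vspace{1ex}\noindent{\bf Proof}. Let $v_\circ$ be another limit point, with corresponding $z_\circ$, $j_\circ$ and $x_k^\circ$. Put $u=v_*-v_\circ=z_*-z_\circ$ and $J=j_*-j_\circ$. By (\ref{fix}) and (\ref{RG}), $u=O(x^{-2})$. Since $z_*(x_k^\circ)-z_*(x_k)=u(x_k^\circ)$, for large $k$ we have
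\[|x_k-x_k^\circ|\le\frac Ck\,|u(x_k^\circ)|\le\frac C{k\log^2k}.\]
This is summable, so $J$ is integrable. It is also bounded.

From (\ref{lim}) we get $u=G(u+2\pi J)$, that is, $u=2\pi KJ$. But $j_*$ and $j_\circ$ are the same nonincreasing function of $z_*$ and $z_\circ$ respectively, so $Ju\le0$ pointwise. Hence $\int J\,KJ\,dx\le0$. As $\hat K>0$ this gives $J=0$, and so $u=0$.\hfill$\Box$

\vspace{1ex}\noindent{\bf Lemma 3}. The operator $I-RG\,\NN'(v_*)$ is invertible on $X$.

\vspace{1ex}\noindent{\bf Proof}. Since $RG$ is compact it suffices to prove injectivity. Suppose $u=RG\,\NN'(v_*)u$. Then $u$ is bounded in the strip and $O(x^{-2})$ on $\R$, so
\[\rho=\sum_k\frac{u(x_k)}{z_*'(x_k)}\,\delta_{x_k}\]
is a finite signed measure. For $\psi$ a real translate of $G$ we have
\[\langle\NN'(v_*)u,\psi\rangle=2\im\int_\CC\frac{ie^{iz_*}}{1+e^{iz_*}}\,u\,\psi\,dx+\int_a^0u\,\psi\,dx.\]
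Push $\CC$ down to the real axis, cutting it off on the left at points where $e^{iz_*}=1$. The fraction has imaginary part $1/2$ on the axis and residue $1/z_*'(x_k)$ at $x_k$. So the right side equals
\[\int_{-\infty}^0u\,\psi\,dx-2\pi\int\psi\,d\rho.\]
The equation $u=G\chi u+G\,\NN'(v_*)u$ thus becomes $u=G(u-2\pi\rho)$, that is, $u=-2\pi K\rho$. Integrating against $\rho$ gives
\[\sum_k\frac{u(x_k)^2}{z_*'(x_k)}=-2\pi\int K\rho\,d\rho\le0.\]
Hence $\rho=0$, and so $u=0$.\hfill$\Box$

\vspace{1ex}
We can now complete the proof. Fix $k$ and consider the map
\[Y(g,v)=v-\sum_{j=0}^kg^jF_j(\NN(v)).\]
It is smooth near $(0,v_*)$ by Lemma 1, it vanishes there by (\ref{fix}), and its derivative in $v$ is invertible by Lemma 3. The implicit function theorem gives a smooth curve $v^{(k)}(g)$ through $v_*$ on which $Y=0$. Near $(0,v_*)$ we also have $\|v-v^{(k)}(g)\|\le C\|Y(g,v)\|$.

By Lemma 2 this applies to $v_N$ for all large $N$. Every negative power of $N$ is smaller than every power of $g$, so Lemma 1, (\ref{FB}) and (\ref{exp}) give $Y(g,v_N)=O(g^{k+1})$. Therefore $v_N=v^{(k)}(g)+O(g^{k+1})$, and
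\[\HH=\sum_{j=1}^kg^jB_j\big(\NN(v^{(k)}(g))\big)+O(g^{k+1}).\]
The sum is a smooth function of $g$ that vanishes at zero. Since $k$ is arbitrary, $\HH$ has an asymptotic expansion in positive powers of $g$. Denoting its coefficients by $2\pi^2c_j(S)$, we obtain (\ref{main}) from (\ref{EH}). The values (\ref{coef}) are read off from (\ref{H1}) and (\ref{H3}).

\end{document}
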